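\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\btau}{\boldsymbol{\tau}}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{The edge of the Littlewood--Richardson rule\\ for symmetric groups}
\author{Claude}
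\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

\subsection{Overview}

\subsubsection{}
Let $V^\la$ and $V^\mu$ be irreducible representations of two symmetric
groups. Their outer product decomposes by the Littlewood--Richardson rule,
$$
\Ind_{S(|\la|)\times S(|\mu|)}^{S(|\la|+|\mu|)} V^\la\otimes V^\mu
=\bigoplus_\nu c^\nu_{\la\mu}\,V^\nu .
$$
Choose $\nu$ with probability proportional to $c^\nu_{\la\mu}\dim\nu$, and
denote the resulting random partition by $\la\circ\mu$. The operation extends
to independent random partitions and is associative.

We prove that the longest rows of $\la\circ\mu$ fluctuate like the largest
eigenvalues of a Gaussian Hermitian matrix. The only hypothesis is that one
explicit number attached to each factor tends to zero. The diagrams need not
have limit shapes, comparable sizes, or bounded aspect ratios.

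\subsubsection{}
For the regular representation, the corresponding statement is the theorem of
Baik, Deift, and Johansson \cite{BDJ}, extended to all of the first rows in
\cite{O,BOO,J1}. For outer products, Biane \cite{Bi} showed that the limit
shape is given by free convolution, and \'Sniady \cite{S} showed that the
global fluctuations are Gaussian. These results concern sums over all boxes
and do not detect individual rows. To our knowledge, the fluctuations of the
first row of an outer product of two large irreducible representations had
not been determined.

\subsubsection{}
The closest results concern the unitary group. Ahn \cite{A} obtained the Airy
point process for tensor products of representations of $U(N)$ in which each
limit shape occurs sufficiently many times, and for certain sums of unitarily
invariant matrices. Ji and Park \cite{JP} proved the Tracy--Widom limit for
the free sum of two matrices under power law assumptions at the spectral
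edges. Our argument uses neither of their methods.

We will need the edge behavior of a random standard tableau of given shape.
Gorin and Rahman \cite{GR} found the determinantal structure of such tableaux.
Bulk limits for dilated shapes were obtained in \cite{BBFM}, and Tracy--Widom
fluctuations for the square in \cite{M}. The analogous edge problem for
Gelfand--Tsetlin patterns was studied in \cite{DM}.

\subsection{The $R$-transform of a diagram}

\subsubsection{}
Let $\la$ be a nonempty partition. Let $x_i$ and $y_j$ be the contents of its
addable and removable boxes. The two sequences interlace, the largest $x_i$
is $\la_1$, and
\begin{equation}\label{F}
F_\la(u)=\frac{\prod(u-x_i)}{\prod(u-y_j)}=u-\sum_j\frac{b_j}{u-y_j}\,,
\qquad b_j>0\,.
\end{equation}
The function $1/F_\la$ is the Cauchy transform of Kerov's
\emph{transition measure} \cite{K}. The mass of its top atom is
\begin{equation}\label{m}
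m_\la=\frac1{F'_\la(\la_1)}=\frac{\dim\la^+}{(|\la|+1)\dim\la}\,,
\end{equation}
where $\la^+$ is obtained by adding a box to the first row.

\subsubsection{}
By \eqref{F}, $F_\la$ is an increasing, strictly concave bijection from
$[\la_1,\infty)$ to $[0,\infty)$. For $w>0$, let $u>\la_1$ solve
$F_\la(u)=w$, and set
$$
R_\la(w)=u-w\,.
$$
This is the $R$-transform of the transition measure, evaluated at $1/w$. It is
positive, decreasing, and strictly convex. Define
\begin{align*}
t_\la(w)&=-R'_\la(w)=1-1/F_\la'(u)\,,\\
\si_\la(w)&=\left(\tfrac12 w^2R''_\la(w)\right)^{1/3},\\
\ep_\la(w)&=\frac1{u-\la_1}
\left(\frac{2F_\la(u)}{|F_\la''(u)|}\right)^{1/3}.
\end{align*}
As $w$ runs from $0$ to $\infty$, $t_\la(w)$ decreases from $1-m_\la$ to $0$.

\subsubsection{}
Let $\la^1,\dots,\la^r$ be partitions. The equation
\begin{equation}\label{crit}
t_{\la^1}(w)+\dots+t_{\la^r}(w)=1
\end{equation}
has a solution $w>0$, necessarily unique, if and only if
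$\sum(1-m_{\la^a})>1$. In that case we put
\begin{equation}\label{Es}
E=w+\sum_a R_{\la^a}(w)\,,\qquad \si^3=\sum_a\si_{\la^a}(w)^3 .
\end{equation}

\subsection{The Airy limit}

\subsubsection{}
Let $\fa_1>\fa_2>\cdots$ be the Airy point process, so $\fa_1$ has the GUE
Tracy--Widom law. In asymptotic statements, all data depend on an index
$n\to\infty$, which is usually suppressed. Convergence of infinite random
sequences means convergence in law of every initial segment.

\begin{Theorem}\label{T1}
Let $\la,\mu$ be any two sequences of partitions, and let $w>0$ satisfy
$t_\la(w)+t_\mu(w)=1$. If $\ep_\la(w)\to0$ and $\ep_\mu(w)\to0$, then
$\nu=\la\circ\mu$ satisfies
\begin{equation}\label{main}
\left(\frac{\nu_i-E}{\si}\right)_{i\ge1}\longrightarrow(\fa_i)_{i\ge1}\,.
\end{equation}
\end{Theorem}

Suppose $\la$ has $O(\sqrt n)$ rows and columns, $w\asymp\sqrt n$, and
$t_\la(w)$ stays away from $0$ and $1$. Then \eqref{F} gives
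$|F''_\la(u)|\ge c/\sqrt n$, so the hypothesis on $\la$ holds as soon as
$u-\la_1\gg n^{1/3}$.

\subsubsection{}
For example, let $\la=\mu$ be the rectangle with $p$ rows of length $q>p$.
Then $F_\la(u)=u-pq/(u-q+p)$, and we find $w=q-p$,
$$
E=q-p+2\sqrt{pq}\,,\qquad \si^3=\frac{(q-p)^2}{4\sqrt{pq}}\,,\qquad
\ep_\la(w)^{-3}\asymp p\left(1-\frac pq\right)^2 .
$$
Here the hypothesis is also necessary for \eqref{main}. If it fails, then
along a subsequence either $p$ or $\si$ is bounded. In the first case $\nu$
has boundedly many rows, and in the second the rescaled rows lie on a lattice
whose mesh does not tend to zero.

\subsubsection{}\label{reg}
For more than two factors, we work in Biane's scaling. Let $J\subset(0,\infty)$
be an open interval. A sequence $\ka$ of partitions, possibly random, is
\emph{regular on $J$} if the following conditions hold.
\begin{enumerate}
\item[(a)] With probability tending to $1$, $\ka$ has at most $C\sqrt n$ rows
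and columns.
\item[(b)] The transition measure of $\ka$, rescaled by $n^{-1/2}$, converges
in probability to a nonrandom measure which is not a point mass. Let $F_\infty$
be the reciprocal of its Cauchy transform.
\item[(c)] Every $\omega\in J$ equals $F_\infty(u_\infty)$ for a point
$u_\infty$ such that $\PP\big(\ka_1\le(u_\infty-c)\sqrt n\big)\to1$ for some
$c>0$.
\end{enumerate}
We then write $R_\infty(\omega)=u_\infty-\omega$.

\begin{Theorem}\label{T2}
Fix $r\ge2$. Let $\la^1,\dots,\la^r$ be nonrandom and regular on $J$, with
limits $R_{a,\infty}$. Suppose $\sum_a R'_{a,\infty}(\omega)=-1$ for some
$\omega\in J$. Then \eqref{crit} is solvable for large $n$, and
$\nu=\la^1\circ\dots\circ\la^r$ satisfies \eqref{main}.
\end{Theorem}

\subsubsection{}
Let $N\la$ be obtained from $\la$ by replacing each box by an $N\times N$
square. For such diagrams there is a sharp threshold.

\begin{Theorem}\label{T3}
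Fix nonempty partitions $\la^1,\dots,\la^r$. Let
$\nu=N\la^1\circ\dots\circ N\la^r$ and $N\to\infty$.
\begin{enumerate}
\item[(i)] If $\sum(1-m_{\la^a})>1$, then
$\big((\nu_i-NE)/(N^{1/3}\si)\big)_{i\geq 1}\to(\fa_i)_{i\geq 1}$, with $E$ and
$\si$ given by \eqref{Es} for the undilated diagrams.
\item[(ii)] If $\sum(1-m_{\la^a})<1$, then $\nu_1=N\sum\la^a_1$ with
probability tending to $1$.
\end{enumerate}
\end{Theorem}

For three $N\times N$ squares, the centering in (i) is $2\sqrt2\,N$ and the
scale is $(\sqrt2\,N/9)^{1/3}$. The borderline case $\sum(1-m_{\la^a})=1$,
which includes two squares, is not treated here. The corresponding results
for columns follow by transposition.

\subsection{Plan of the paper}

In Section \ref{S1}, the sum of the first $k$ rows of $\la\circ\mu$ is written
as a maximum involving only the first $k$ rows of two independent random
tableaux. In Section \ref{S2}, these rows are shown to converge to the Airy
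line ensemble, with a bound that confines the maximum to a bounded window.
The limit of the maximum therefore does not depend on the shapes. It is
identified in Section \ref{S3} by comparison with the regular representation,
and the three theorems follow.

Section \ref{S2} relies on a convergence of finite-dimensional distributions,
Proposition \ref{fdd}. Its proof is a steepest descent argument, independent
of the rest, and occupies Section \ref{S4}.

\section{A variational formula}\label{S1}

\subsection{Random tableaux}

\subsubsection{}
By a \emph{tableau} of shape $\la$ we mean a filling of $\la$ by distinct
numbers in $(0,1)$ which increases along rows and columns. The tableaux of
shape $\la$ form a set of volume $\dim\la/|\la|!$. Choose one uniformly, and
let $\la(t)$ be the diagram formed by the entries at most $t$. Thus $\la_i(t)$
is a nondecreasing, right-continuous function of $t\in[0,1]$. If $\la$ is
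random, we first sample $\la$ and then the tableau.

\subsubsection{}
Let $\row(P)$ be the word obtained by reading the rows of $P$ from left to
right, beginning with the last row. We use the following facts, see
\cite[Chapters 2, 3, 5 and Appendix A]{F}.

A word with distinct letters is Knuth equivalent to $\row(P)$ for a unique
$P$. The sum of the first $k$ row lengths of $P$ is the largest size of a
union of $k$ increasing subsequences of the word (Greene's theorem). Knuth
equivalence is preserved by concatenation and by deletion of all letters above
a given level. Reversing both the word and the order of the alphabet induces a
shape-preserving involution on tableaux. Finally, let $P\cdot Q$ be the
tableau of $\row(P)\row(Q)$. Every tableau of shape $\nu$ equals $P\cdot Q$
for exactly $c^\nu_{\la\mu}$ pairs of shapes $\la,\mu$.

\subsubsection{}
For $\bt=(t_1,\dots,t_k)\in[0,1]^k$, let $L_P(\bt)$ be the largest size of a
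union of $k$ increasing subsequences of $\row(P)$, the $j$th of which uses
only letters at most $t_j$. If $P$ has shape $\la$, then
\begin{equation}\label{Lup}
L_P(\bt)\le\sum_j\la_1(t_j)\,.
\end{equation}

\begin{Proposition}\label{var}
Let $P,Q$ be independent uniform tableaux of shapes $\la,\mu$. Let
$\nu=\la\circ\mu$ and fix $\theta\in(0,1]$. Then, in law and jointly in $k$,
\begin{equation}\label{eqvar}
\nu_1(\theta)+\dots+\nu_k(\theta)=
\max_{\bt\in[0,\theta]^k}\big[L_P(\bt)+L_Q(\theta-\bt)\big]\,.
\end{equation}
\end{Proposition}

\begin{proof}
The map $(P,Q)\mapsto P\cdot Q$ is piecewise a permutation of coordinates.
Hence $P\cdot Q$ has shape $\la\circ\mu$, as in \cite{RS}, and is uniform given
its shape. So $\nu(\theta)$ is the shape of $P_{\le\theta}\cdot Q_{\le\theta}$.

Given its shape, $Q_{\le\theta}$ is a uniform filling by numbers in
$(0,\theta)$. Its law is unchanged by the involution which reverses the word
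and replaces each letter $x$ by $\theta-x$. Denote that operation on words by
$*$. Then $\nu(\theta)$ is distributed as the shape of
$\row(P_{\le\theta})\row(Q_{\le\theta})^*$.

An increasing subsequence of this word consists, for some level $t_j$, of an
increasing subsequence of the first factor below $t_j$ and one of the second
factor above $t_j$. The latter corresponds to an increasing subsequence of
$\row(Q)$ below $\theta-t_j$. Greene's theorem gives \eqref{eqvar}.
\end{proof}

By conditioning, the Proposition also holds for independent random $\la,\mu$.

\subsection{Reduction to $k$ rows}

\subsubsection{}
A \emph{path} is a nonincreasing, left-continuous step function $\pi$ on an
interval $(a,b]$, with positive integer values. For a sequence of functions
$f=(f_i)$, let $f[\pi]$ be the sum of $f_i(b')-f_i(a')$ over the maximal
intervals $(a',b']$ on which $\pi$ has a constant value $i$. For
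$t_1\le\dots\le t_k$, define
$$
\Lambda(f;\bt)=\sum_{i=1}^kf_i(t_1)+\sup\sum_{j=1}^kf[\pi_j]\,.
$$
The supremum is over paths $\pi_j:(t_1,t_j]\to\{1,\dots,j\}$ with
$\pi_j<\pi_{j+1}$ on $(t_1,t_j]$. Extend $\Lambda$ to all $\bt$ by symmetry.

The following properties are immediate. The value $\Lambda(f;\bt)$ depends
only on $f_1,\dots,f_k$ restricted to $[\min t_j,\max t_j]$, and is Lipschitz
in them for the uniform norm, with constant $k(k+2)$. It is positively
homogeneous in $f$ and invariant under increasing affine changes of time.
Adding one function $h$ to every $f_i$ adds $\sum h(t_j)$. If the $f_i$ are
constant, then $\Lambda=f_1+\dots+f_k$.

\subsubsection{}
The next Lemma is a tableau version of a locality property of last passage
values, compare \cite{DZ}.

\begin{Lemma}\label{loc}
If $P$ has shape $\la$, then $L_P(\bt)=\Lambda(\la(\cdot);\bt)$.
\end{Lemma}

\begin{proof}
Let $t_1\le\dots\le t_k$. Say that $\pi$ covers an entry $s$ of row $i$ if
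$\pi(s)=i$. A set of entries is an increasing subsequence of $\row(P)$ exactly
when some path covers it. So $L_P(\bt)$ is the largest number of entries
covered by paths $\pi_j$ defined on $(0,t_j]$. We modify an optimal family in
three steps, without lowering this number.

First, extend $\pi_j$ by zero after $t_j$ and sort the $k$ values at each time.
Order statistics of nonincreasing functions are nonincreasing, and the $j$th
smallest vanishes exactly after $t_j$. So we may assume
$\pi_1\le\dots\le\pi_k$.

Second, for $j=2,\dots,k$ in turn, replace $\pi_j$ on $(0,t_j]$ by
$\max(\pi_j,\pi_{j-1}+1)$. A path is moved only from a row occupied by an
earlier path, so no entry is uncovered. Now $\pi_j<\pi_{j+1}$ on $(0,t_j]$.

Third, replace $\pi_j$ by $\min(\pi_j,j)$. The strict inequalities persist.
Suppose $\pi_j\ge j$ exactly on $(0,s]$. The entries it covered there lie in
distinct columns of $\la(s)$, each of length at least $j$. Their number is at
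most $\la_j(s)$, which is the number covered by the new path on $(0,s]$.

The resulting paths are disjoint, and $\pi_j=j$ on $(0,t_1]$. These are
precisely the families in the definition of $\Lambda$.
\end{proof}

\section{The first rows of a random tableau}\label{S2}

\subsection{Airy windows}

\subsubsection{}
Let $\cA_1>\cA_2>\cdots$ be the Airy line ensemble \cite{PS,CH}. It is a
stationary sequence of continuous random functions on $\mathbb{R}$, and
$(\cA_i(0))$ has the law of $(\fa_i)$. Its values at finitely many times form
a determinantal process with kernel
\begin{equation}\label{ext}
\mathsf A(\tau,\xi;\tau',\xi')=
\left(\int_0^\infty-\,\mathbf 1_{\tau<\tau'}\int_{-\infty}^\infty\right)
e^{\zeta(\tau'-\tau)}\Ai(\xi+\zeta)\Ai(\xi'+\zeta)\,d\zeta\,.
\end{equation}

\subsubsection{}
Let $w>0$, $R$, $t\in(0,1)$, $\si$ be nonrandom sequences with
\begin{equation}\label{range}
\si\to\infty\,,\qquad \si^2/w=o\big(\min(t,1-t)\big)\,.
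\end{equation}
Given partitions $\ka$, possibly random, set
$$
X_i(\tau)=\frac{\ka_i(s)-R-ws}{\si}\,,\qquad
s=t+\frac{2\si^2}{w}\,\tau\in[0,1]\,.
$$
We say $\ka$ has an \emph{Airy window} with data $(w,R,t,\si)$ if:
\begin{enumerate}
\item[(W1)] $(X_i(\tau))_{i\ge1}$ converges in law to
$(\cA_i(\tau)-\tau^2)_{i\ge1}$, uniformly for $\tau$ in compact sets;
\item[(W2)] for every $c>0$, the variables $\sup_\tau\,(X_1(\tau)+c|\tau|)$ are
tight, the supremum being over the whole domain.
\end{enumerate}

\begin{Proposition}\label{win}
If $\la$ is nonrandom and $\ep_\la(w)\to0$, then $\la$ has an Airy window with
data $(w,R_\la(w),t_\la(w),\si_\la(w))$.
\end{Proposition}

Since the sequence is arbitrary, the convergence is uniform as
$\ep_\la(w)\to0$. We may therefore apply the Proposition conditionally on a
random diagram.

\subsubsection{}\label{scales}
We first check \eqref{range}. Drop $\la$ and $w$ from the notation, let
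$F(u)=w$, and put
$$
d=u-\la_1\,,\qquad \rho=(1-t)w=\frac{F(u)}{F'(u)}\,,\qquad
\ell=\frac\rho\si\,.
$$
From $R''=-F''/F'^3$, we obtain
\begin{equation}\label{ell}
\frac{|F''(u)|}{2F(u)}=\frac1{\ell^3}\,,\qquad \ep=\frac\ell d\,.
\end{equation}
Concavity and $F(\la_1)=0$ give $d\le\rho$. Formula \eqref{F} gives
$|F''(u)|\le2(F'(u)-1)/d$, that is, $\ell^{-3}\le t/(d\rho)$. Hence
\begin{equation}\label{ineq}
\frac1\si\le\ep\,,\qquad \frac{\si}{\ell}=\frac{\si^2}\rho\le t\,\ep\,.
\end{equation}
In particular, $\si^2/w\le t(1-t)\ep$, and \eqref{range} follows.

The analytic part of Proposition \ref{win} is the following statement, proved
in Section \ref{S4}.

\begin{Proposition}\label{fdd}
If $\ep_\la(w)\to0$, then the convergence in \textup{(W1)} holds for
finite-dimensional distributions.
\end{Proposition}

\subsection{Concavity}

\subsubsection{}
Passing from finite-dimensional to uniform convergence by resampling is an idea
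of \cite{CH,DNV}. For tableaux it takes a simple form in terms of the sums
$S_k(s)=\la_1(s)+\dots+\la_k(s)$.

\begin{Lemma}\label{conc}
Fix $s_0<s_1$ and condition on $\la(s)$ for all $s\notin(s_0,s_1)$. Let
$m=S_k(s_1)-S_k(s_0)$. Then the process $S_k(s)-S_k(s_0)$ on $[s_0,s_1]$
stochastically dominates the counting function of $m$ independent uniform
points of $(s_0,s_1)$.
\end{Lemma}

\begin{proof}
The entries of $\la(s_1)/\la(s_0)$ form a uniform increasing filling by numbers
in $(s_0,s_1)$. Let $D$ be the part of this skew shape in the first $k$ rows,
and let $U$ be the uniform measure on increasing fillings of $D$ alone. Under
$U$, the set of entries is a sample of $m$ independent uniform points.

The true law of the filling of $D$ has a density with respect to $U$,
proportional to the volume of its extensions to the lower rows. This density
is a decreasing function of the entries. The support of $U$ is closed under
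coordinatewise maximum and minimum, so $U$ satisfies the FKG inequality
\cite{KR}. Therefore the true entries are stochastically smaller than under
$U$.
\end{proof}

Let $Y=X_1+\dots+X_k$. A binomial variable is at least its mean minus $1$ with
probability at least $1/2$. We obtain:
\begin{enumerate}
\item[($*$)] Given the process outside an open interval, and a fixed $\tau$ in
the closed interval, $Y(\tau)$ is at least the value at $\tau$ of the chord of
$Y$, minus $1/\si$, with probability at least $1/2$.
\end{enumerate}

\subsubsection{Proof of (W1)}
By Proposition \ref{fdd}, it suffices to bound the modulus of continuity of $Y$
on a compact interval, for each $k$. Cover a slightly larger interval by a mesh
$\tau_j=j\delta$, and let $\Omega=\max_j|Y(\tau_{j+1})-Y(\tau_j)|$. The limit
process is continuous, so for every $\eta>0$,
\begin{equation}\label{Om}
\lim_{\delta\to0}\limsup_{n\to\infty}\PP(\Omega>\eta)=0\,.
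\end{equation}

Call $\tau\in[\tau_{j+1},\tau_{j+2})$ high if $Y(\tau)-Y(\tau_j)>4\eta$.
Restrict $\tau$ to a finite set and $j$ to one parity. The event that a given
$\tau$ is the last high point is determined by the process outside
$(\tau_j,\tau)$. On this event, the chord at $\tau_{j+1}$ exceeds
$Y(\tau_j)+2\eta$. By ($*$), $\Omega>\eta$ with conditional probability at
least $1/2$, once $1/\si<\eta$. We sum over $\tau$ and both parities, and let
the finite set become dense. A high point exists with probability at most
$4\,\PP(\Omega>\eta)$.

For the other direction, suppose $|Y(\tau_{j+1})-Y(\tau_j)|\le\eta$. For large
$n$, the corresponding increment of $S_k$ satisfies
$m\le2k\si^2\delta+\si\eta\le3k\si^2\delta$. By Lemma \ref{conc} and the
Dvoretzky--Kiefer--Wolfowitz inequality \cite{Ma}, the conditional probability
that $Y$ falls more than $\eta$ below its chord on $[\tau_j,\tau_{j+1}]$ is at
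most
$$
2\exp(-2\eta^2\si^2/m)\le2\exp\big(-2\eta^2/(3k\delta)\big)\,.
$$
The sum over the $O(1/\delta)$ intervals tends to $0$ with $\delta$. Together
with \eqref{Om}, the two bounds prove (W1). \qed

\subsubsection{Proof of (W2)}
Take $k=1$. In a finite set of times $\tau\ge T$, consider the last one with
$Y(\tau)-Y(0)>-c\tau$, and apply ($*$) to the interval $(0,\tau)$ and the point
$T$. As above, we find
$$
\PP\big(Y(\tau)-Y(0)>-c\tau\text{ for some }\tau\ge T\big)\le
2\,\PP\big(Y(T)-Y(0)>-cT-1/\si\big).
$$
The upper limit of the right side is at most
$2\,\PP(\cA_1(T)-\cA_1(0)\ge T^2-cT)$, which tends to $0$ as $T\to\infty$ by
stationarity. The range $\tau\le-T$ is symmetric, and $[-T,T]$ is covered by
(W1). Proposition \ref{win} is proved. \qed

\subsection{Random diagrams}

\subsubsection{}
Let $\ka$ be regular on $J$. By conditions (b) and (c) of Section \ref{reg},
the rescaled function $F_\ka$ converges uniformly on a complex neighborhood of
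each $u_\infty$. Hence, in probability,
\begin{equation}\label{Rconv}
n^{-1/2}R_\ka(\sqrt n\,\omega)\to R_\infty(\omega)
\end{equation}
with all derivatives, locally uniformly on $J$. The limit measure is not a
point mass, so $0<-R_\infty'<1$ and $R''_\infty>0$. If $w/\sqrt n$ tends to a
point of $J$, then $\si_\ka(w)\asymp n^{1/6}$ and $\ep_\ka(w)=O(n^{-1/6})$
with probability tending to $1$.

Conditionally on $\ka$, we thus have an Airy window with random data. Formula
\eqref{Rconv} is too weak to make the data nonrandom. The next Lemma obtains
the required precision from one-point distributions.

\begin{Lemma}\label{cent}
Let $\ka$ be regular on $J$. Let $R$ be nonrandom functions such that
$n^{-1/2}R(\sqrt n\,\omega)\to R_\infty(\omega)$ with two derivatives, locally
uniformly on $J$. For a sequence $w$ with $w/\sqrt n$ tending to a point of
$J$, put $t=-R'(w)$ and $\si^3=w^2R''(w)/2$. Suppose that for every such
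sequence
\begin{equation}\label{hyp}
\frac{\ka_1(t)-R(w)-wt}\si\longrightarrow\fa_1\,.
\end{equation}
Then, for every such sequence, $\ka$ has an Airy window with data
$(w,R(w),t,\si)$.
\end{Lemma}

\begin{proof}
Define the concave function $E_\ka(s)=\inf_{w'>0}\,(R_\ka(w')+sw')$. Fix $\tau$
and let $s=t+2\si^2\tau/w$. Define $w_1,w_2$ by $-R'(w_1)=s=t_\ka(w_2)$. Both
are $w(1+o(1))$, the second in probability. By Taylor's formula,
$$
R(w_1)+sw_1=R(w)+sw-\si\tau^2+o(\si)\,.
$$
Write
$$
\frac{\ka_1(s)-R(w_1)-sw_1}\si=\frac{\ka_1(s)-E_\ka(s)}\si+D\,,
$$
where $D$ depends on $\ka$ but not on the tableau. The left side tends to
$\fa_1$ by \eqref{hyp}. By Proposition \ref{win} at $w_2$, the conditional law
of the first term on the right, given $\ka$, also tends to that of $\fa_1$.
Therefore
$$
\EE e^{iy\fa_1}\cdot\big(\EE e^{iyD}-1\big)\to0\,,\qquad y\in\mathbb{R}\,.
$$
The first factor is nonzero near $y=0$, so $D\to0$ in probability.

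We have shown that the concave functions
$\tau\mapsto(E_\ka(s)-R(w)-ws)/\si$ converge pointwise in probability to
$-\tau^2$. Their maxima and maximizers therefore tend to $0$. The maximum of
$E_\ka(s)-ws$ is $R_\ka(w)$, attained at $s=t_\ka(w)$. Thus, in probability,
$$
\frac{R_\ka(w)-R(w)}\si\to0\,,\qquad
\frac{t_\ka(w)-t}{\si^2/w}\to0\,,\qquad \frac{\si_\ka(w)}\si\to1\,,
$$
the last by \eqref{Rconv}. Now apply Proposition \ref{win} conditionally on
$\ka$. Replacing the random data by $(w,R(w),t,\si)$ changes the two
coordinates by affine maps tending to the identity. Both (W1) and (W2) are
preserved.
\end{proof}

\subsubsection{}\label{Pl}
Let $\mathsf{Pl}(z)$ denote a Poissonized Plancherel partition, with law
$$
e^{-z}z^{|\ka|}\left(\frac{\dim\ka}{|\ka|!}\right)^2 .
$$
Its tableau is the tableau of a word of Poisson$(z)$ length with independent
uniform letters. Hence, in law,
$$
\mathsf{Pl}(z)(t)=\mathsf{Pl}(tz)\,,\qquad
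\mathsf{Pl}(z)\circ\mathsf{Pl}(z')=\mathsf{Pl}(z+z')\,.
$$
As $z\to\infty$, the rescaled transition measure tends to the semicircle law
\cite{K}, and by \cite{O,BOO,J1},
\begin{equation}\label{bdj}
\big(z^{-1/6}(\mathsf{Pl}(z)_i-2\sqrt z)\big)_{i\ge1}
\longrightarrow(\fa_i)_{i\ge1}\,.
\end{equation}
So $\mathsf{Pl}(an)$ is regular on $(\sqrt a,\infty)$, with
$R_\infty(\omega)=a/\omega$. For $R(w)=an/w$, hypothesis \eqref{hyp} is
\eqref{bdj} with $z=(an/w)^2$. Taking $w=\sqrt n$, we conclude:

\begin{Corollary}\label{Plw}
For fixed $a\in(0,1)$, $\mathsf{Pl}(an)$ has an Airy window with data
$(\sqrt n,\ a\sqrt n,\ a,\ a^{1/3}n^{1/6})$.
\end{Corollary}

\section{Outer products}\label{S3}

\subsection{Two factors}

\subsubsection{}
Theorem \ref{T1} follows from Proposition \ref{win} and the case $\theta=1$ of
the next result. The way the limit is identified goes back to Johansson's
observation \cite{J2} that the maximum of a sum of two independent parabolic
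Airy processes is again Tracy--Widom distributed. See \cite{DZ} for the
composition law with several paths.

\begin{Proposition}\label{prod}
Let $\ka$ and $\hat\ka$ be independent and have Airy windows with data
$(w,R,t,\si)$ and $(w,\hat R,\hat t,\hat\si)$. Suppose
$\theta=t+\hat t\le1$. Then $\nu=\ka\circ\hat\ka$ satisfies
$$
\left(\frac{\nu_i(\theta)-R-\hat R-w\theta}{S}\right)_{i\ge1}
\longrightarrow(\fa_i)_{i\ge1}\,,\qquad S^3=\si^3+\hat\si^3 .
$$
\end{Proposition}

\subsubsection{Proof of Proposition \ref{prod}}
Let $Z_k$ be the sum of the first $k$ rescaled rows. Passing to a subsequence,
we may assume that $\alpha=\si/S$ and $\beta=\hat\si/S$ converge. Let
$X,\hat X$ be the processes of the two windows, and put
$$
f_i(\tau)=\alpha X_i(\tau/\alpha^2)\,,\qquad
g_i(\tau)=\beta\hat X_i(\tau/\beta^2)\,.
$$
Substitute $t_j=t+2S^2\tau_j/w$ in \eqref{eqvar} and use Lemma \ref{loc}. The
two windows have the same slope $w$, so the linear terms add up to
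$k(R+\hat R+w\theta)$ for every $\bt$. We obtain, in law and jointly in $k$,
\begin{equation}\label{Zk}
Z_k=\max_{\btau}\big[\Lambda(f;\btau)+\Lambda(g;-\btau)\big]\,.
\end{equation}
The value at $\btau=0$ is $\sum_{i\le k}(f_i(0)+g_i(0))$, which is tight. By
\eqref{Lup} and (W2), there is a tight sequence $C\ge0$ with
\begin{equation}\label{bds}
\Lambda(f;\btau)\le k\alpha C-\frac1\alpha\sum|\tau_j|\,,\qquad
\Lambda(g;-\btau)\le k\beta C-\frac1\beta\sum|\tau_j|\,.
\end{equation}

Suppose first that $\beta\to0$. By \eqref{bds}, every maximizer in \eqref{Zk}
tends to $0$ in probability. At a maximizer, the second term is at most
$k\beta C$. The first term differs from $\sum_{i\le k}f_i(0)$ by a quantity
tending to $0$, by (W1) and the Lipschitz property of $\Lambda$. The value at
$\btau=0$ gives the matching lower bound. Hence
$Z_k-\sum_{i\le k}X_i(0)\to0$ in probability, as required. The case
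$\alpha\to0$ is symmetric.

Now let $\alpha\to\alpha_0>0$ and $\beta\to\beta_0>0$. By \eqref{range}, the
domain in \eqref{Zk} eventually contains any fixed cube $[-T,T]^k$. Let
$Z_k^T$ be the maximum over this cube. By \eqref{bds},
\begin{equation}\label{trunc}
\lim_{T\to\infty}\limsup_{n\to\infty}\PP(Z_k\ne Z_k^T)=0\,.
\end{equation}
By (W1) and the Lipschitz property, $(Z^T_k)_{k\ge1}$ converges to a law $M_T$
which depends only on $T$, $\alpha_0$, and $\beta_0$.

By Corollary \ref{Plw}, all of this applies to the pair
$\mathsf{Pl}(\alpha_0^3n)$, $\mathsf{Pl}(\beta_0^3n)$, with the same laws
$M_T$. For that pair, $\theta=1$ and $\nu=\mathsf{Pl}(n)$. So \eqref{bdj} and
\eqref{trunc} show that $M_T$ tends to the law of
$(\fa_1+\dots+\fa_k)_{k\ge1}$ as $T\to\infty$. Applying \eqref{trunc} to the
original pair completes the proof. \qed

\subsection{Several factors}

\subsubsection{}
We use Biane's theorem \cite{Bi} in the following form. If two independent
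sequences satisfy conditions (a) and (b) of Section \ref{reg}, then so does
their outer product, and its limit measure is the free convolution of the two
limits. By definition, free convolution adds the functions
$F_\infty^{-1}(\omega)-\omega$ for large $\omega$.

\subsubsection{Proof of Theorem \ref{T2}}
The function $-\sum R'_{a,\infty}$ is strictly decreasing and equals $1$ at a
point $\omega_0\in J$. By \eqref{Rconv}, equation \eqref{crit} has a solution
asymptotic to $\omega_0\sqrt n$. Shrink $J$ around $\omega_0$ so that
$-\sum_{a<r}R'_{a,\infty}<1$ on $J$. Put
$$
\nu^j=\la^1\circ\dots\circ\la^j\,,\qquad R^j=R_{\la^1}+\dots+R_{\la^j}\,.
$$
We claim that, for $j<r$, the sequence $\nu^j$ is regular on $J$ with limit
$\sum_{a\le j}R_{a,\infty}$ and satisfies the conclusion of Lemma \ref{cent}
with $R=R^j$. For $j=1$, this is Proposition \ref{win}.

Let $1<j<r$ and assume the claim for $j-1$. The function
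$$
K(\omega)=\omega+\sum_{a\le j}R_{a,\infty}(\omega)
$$
is real analytic and strictly increasing on $(\inf J,\infty)$. Let
$w=\omega'\sqrt n$ with $\omega'\in J$. By \eqref{eqvar} with $k=\theta=1$,
$$
\nu^j_1\le w+\sup_s\big(\nu^{j-1}_1(s)-ws\big)+\sup_s\big(\la^j_1(s)-ws\big)
$$
in a suitable coupling. By (W2), the right side divided by $\sqrt n$ tends to
$K(\omega')$ in probability. Choosing $\omega'<\omega$, we see that for each
$\omega\in J$ there is $c>0$ with
$$
\PP\big(\nu_1^j\le(K(\omega)-c)\sqrt n\big)\to1\,.
$$
By Biane's theorem, $\nu^j$ satisfies (a) and (b), and
$F_\infty(K(\omega))=\omega$ for large $\omega$. By the last display, all
values of $K$ on $(\inf J,\infty)$ lie to the right of the support of the limit
measure. The identity therefore continues analytically to $J$, and $\nu^j$ is
regular on $J$.

The quantities $R$, $t$, and $\si^3$ are additive. So Proposition \ref{prod},
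applied to $\nu^{j-1}$ and $\la^j$, gives hypothesis \eqref{hyp} for $\nu^j$
and $R^j$. Lemma \ref{cent} proves the claim.

Finally, apply Proposition \ref{prod} to $\nu^{r-1}$ and $\la^r$ at the
solution $w$ of \eqref{crit}. Then $\theta=1$, and we obtain \eqref{main}. \qed

\subsection{Dilated diagrams}

We prove Theorem \ref{T3}. Since $F_{N\la}(u)=NF_\la(u/N)$, the sequence $N\la$
is regular on $(0,\infty)$, with $n=N^2$ and $R_\infty=R_\la$. Part (i) is
thus a case of Theorem \ref{T2}.

For part (ii), let $T$ be the last entry in the first row of a uniform tableau
of shape $N\la$. Comparing the volumes of the sets of tableaux of shapes
$(N\la)^+$ and $N\la$, we obtain from \eqref{m}
$$
\EE(1-T)=m_{N\la}=m_\la\,.
$$
Every $t\in(0,1-m_\la)$ equals $t_\la(w)$ for some $w>0$. Strict convexity
gives $R_\la(w)+tw<R_\la(0+)=\la_1$. By Proposition \ref{win}, $\PP(T>t)\to1$.
Since $0\le T\le 1$ and $\EE T=1-m_\la$, it follows that $T\to1-m_\la$ in
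probability.

So the first row of $N\la$ is complete at any fixed time $t>1-m_\la$, with
probability tending to $1$. By \eqref{eqvar} with $k=1$ and induction on $j$,
the first row of $(N\la^1\circ\dots\circ N\la^j)(\theta)$ has length
$N\sum_{a\le j}\la_1^a$ with probability tending to $1$ whenever
$\sum_{a\le j}(1-m_{\la^a})<\theta\le1$. Take $j=r$ and $\theta=1$. \qed

\section{Asymptotics of the correlation kernel}\label{S4}

It remains to prove Proposition \ref{fdd}. The main point is that one pair of
contours, a Szeg\H o curve and a vertical line, works for every diagram.

\subsection{Formula for the kernel}

\subsubsection{}
Call the integers $p_i=\la_i-i$, $i\ge1$, \emph{particles}, and the remaining
integers \emph{holes}. For $x\in\Z$ and $0<t<1$, define
$$
\Theta_{t,x}(u)=(1-t)^{u-x}\,
\frac{\prod_{\text{holes }j<x}(u-j)}{\prod_{\text{particles }j\ge x}(u-j)}\,.
$$
Both products are finite, and
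\begin{equation}\label{shift}
\frac{\Theta_{t,x+1}(u)}{\Theta_{t,x}(u)}=\frac{u-x}{1-t}\,,\qquad
\frac{\Theta_{t,x}(u)}{\Theta_{t,x}(u-1)}=\frac{(1-t)F_\la(u)}{u-x}\,.
\end{equation}
The first identity is clear. The second holds for the empty diagram, where
$F=u$. Adding a box of content $c$ multiplies both of its sides by
$1-(u-c)^{-2}$.

\subsubsection{}
The following is a variant of the formula of Gorin and Rahman \cite{GR}, who
record jump times rather than positions.

\begin{Lemma}\label{ker}
The sets $\{\la_i(t)-i\}\cap\Z_{\ge0}$, for finitely many $t\in(0,1)$, form a
determinantal process with kernel
\begin{multline}\label{K}
\cK(t,x;t',x')=-\mathbf 1_{t<t',\,x\le x'}\frac{(t'-t)^{x'-x}}{(x'-x)!}\\
+\frac1{(2\pi i)^2}\oint\!\int
\frac{\Theta_{t,x}(u)}{\Theta_{t',x'}(v)}\,\frac{dv\,du}{(v-x')(v-u)}\,.
\end{multline}
Here $v$ runs upward along a line $\Re v>\max(x',\la_1)$. The contour for $u$
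lies to the left of this line and positively encircles the particles
$\ge x$.
\end{Lemma}

\begin{proof}
Let $M$ be the number of rows of $\la$. The functions $\la_i(t)-i$, $i\le M$,
are independent Poisson processes started at $-i$, conditioned not to meet and
to end at $p_i$. Put $q_t(x,y)=t^{y-x}/(y-x)!$, which is zero for $y<x$. These
matrices satisfy $q_sq_t=q_{s+t}$ for all real $s,t$. By the Karlin--McGregor
formula and the Eynard--Mehta theorem, see \cite{BR}, the process is
determinantal with kernel
$$
-\mathbf 1_{t<t'}\,q_{t'-t}(x,x')+\sum_{i=1}^M q_{1-t}(x,p_i)\,\psi_i(t',x')\,.
$$
Here $\psi_i(t,y)$ is the linear combination of $q_t(-1,y),\dots,q_t(-M,y)$
determined by $\psi_i(1,p_j)=\delta_{ij}$.

Let $Q(u)=\prod_{i\le M}(u-p_i)$ and $c_i=(p_i+M)!/Q'(p_i)$. For $v\ge-M$, the
function $(v+M)!\,\psi_i(1,v)$ is a polynomial of degree less than $M$. By
interpolation, it equals $c_i\,Q(v)/(v-p_i)$. Therefore
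\begin{align*}
\psi_i(t',x')&=c_i\sum_{v=-M}^{x'}\frac{Q(v)}{(v-p_i)\,(v+M)!}\,
\frac{(t'-1)^{x'-v}}{(x'-v)!}\\
&=\frac{c_i}{2\pi i}\int\frac{dv}{\Theta_{t',x'}(v)\,(v-x')(v-p_i)}\,.
\end{align*}
For the second equality, use
$\Theta_{t,x}(u)=(1-t)^{u-x}\prod_{j=-M}^{x-1}(u-j)/Q(u)$ and close the line to
the left. The integrand is $O(|v|^{-2})$ there because $x'\ge0$. The same
expression for $\Theta$ gives
$c_i\,q_{1-t}(x,p_i)=\Res_{u=p_i}\Theta_{t,x}(u)$, and \eqref{K} follows.
\end{proof}

\subsubsection{}
By \eqref{shift}, the ratio $h_x=\Theta_{t,x}(u)/\Theta_{t,x}(v)$ satisfies
$h_x-h_{x+1}=h_x\,(v-u)/(v-x)$. For $x\ge\la_1$, it has no poles in $u$. The
sum of the diagonal values of $\cK$ therefore telescopes:
\begin{equation}\label{count}
\EE\,\#\{i:\la_i(t)-i\ge x\}=\frac1{(2\pi i)^2}\oint\!\int
\frac{\Theta_{t,x}(u)}{\Theta_{t,x}(v)}\,\frac{dv\,du}{(v-u)^2}\,,
\qquad x\ge0\,.
\end{equation}

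\subsection{Local expansion}

\subsubsection{}
Assume $\ep\to0$. We keep the notation $\si,\rho,\ell,d$ of Section
\ref{scales}, but write $u_*,t_*$ for the numbers called $u,t$ there. By
\eqref{ell} and \eqref{ineq},
$$
1\ll\si\ll\ell\ll d\le\rho=\si\ell\,.
$$
Let $\tau,\xi$ be bounded and put
$$
t=t_*+2\si^2\tau/w\,,\qquad x=R_\la(w)+wt+\si\xi\in\Z\,.
$$
Then $x>0$ for large $n$, since $\si^2=o(wt_*)$. Also,
$$
(1-t)w=\rho-2\si^2\tau\,,\qquad u_*-x=\rho-2\si^2\tau-\si\xi\sim\rho\,.
$$
All estimates below are uniform for bounded $\tau$ and $\xi$.

\subsubsection{}
Let $f=\log\Theta_{t,x}$. We have
\begin{equation}\label{fp}
f'(u)=\log(1-t)+\sum_j\frac{e_j}{u-j}\,,
\end{equation}
where $j$ runs over the holes $j<x$, with $e_j=1$, and the particles $j\ge x$,
with $e_j=-1$. These are distinct integers with $u_*-j\ge d/2$.

\begin{Lemma}\label{local}
Locally uniformly in $z\in\mathbb C$,
$$
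\ell f'(u_*+\ell z)=\xi-2\tau z-z^2+o(1)\,.
$$
\end{Lemma}

\begin{proof}
Let $u=u_*+\ell z$. Termwise in \eqref{F},
$F''(u)=F''(u_*)(1+O(\ep|z|))$. So \eqref{ell} gives
$$
F(u)=w\left(1+\frac z\si-\frac{z^2+o(1)}\ell\right).
$$
Hence $(1-t)F(u)-(u-x)=\si\,(\xi-2\tau z-z^2+o(1))$. Since $u-x\sim\si\ell$,
the second identity in \eqref{shift} yields
$$
\int_{u-1}^uf'=\frac{\xi-2\tau z-z^2+o(1)}\ell\,.
$$
By \eqref{fp}, $f''=O(1/d)=o(1/\ell)$ on the disc $|u-u_*|\le d/4$. So the
integral may be replaced by $f'(u)$.
\end{proof}

The estimate can be integrated and, by Cauchy's formula, differentiated. In
particular,
\begin{equation}\label{cubic}
\frac{\Theta_{t,x}(u_*+\ell z)}{\Theta_{t,x}(u_*)}=
\exp\left(\xi z-\tau z^2-\frac{z^3}3+o(1)\right).
\end{equation}

\subsection{The contours}

\subsubsection{}
Fix $A\ge|\tau|+2$ and let $v_0=u_*+A\ell$.

\begin{Lemma}\label{vert}
For large $n$ and all real $\eta$,
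$$
|\Theta_{t,x}(v_0+i\eta)|\ge\Theta_{t,x}(v_0)\,(1+\eta^2/\ell^2)\,.
$$
\end{Lemma}

\begin{proof}
Let $b=v_0-x$. We have $v_0-j>b$ if $e_j=1$, and $0<v_0-j\le b$ if $e_j=-1$. In
both cases,
$$
\frac{e_j}{(v_0-j)^2+\eta^2}\ge\frac{e_j}{(v_0-j)^2}\cdot\frac{b^2}{b^2+\eta^2}\,.
$$
By Lemma \ref{local}, $-f''(v_0)\ge2/\ell^2$. Summing over $j$, we obtain
$$
\frac{d}{d(\eta^2)}\Re f(v_0+i\eta)\ge
-\frac{f''(v_0)}2\,\frac{b^2}{b^2+\eta^2}\ge
\frac1{\ell^2}\,\frac{b^2}{b^2+\eta^2}\ge\frac1{\ell^2+\eta^2}\,,
$$
since $b\ge\ell$. Now integrate.
\end{proof}

\subsubsection{}
The Szeg\H o curve
$$
|We^{1-W}|=1\,,\qquad |W|\le1\,,
$$
is a simple closed curve around the segment $[0,1)$. It meets the real axis at
one negative point and at $W=1$, which it leaves in the directions
$e^{\pm3\pi i/4}$. Let $a=u_*-x$, and let $\gamma$ be the image of the curve
under $u=x+aW$. Then $\gamma$ passes through $u_*$, lies in $\Re u\le u_*$,
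and encircles all particles $\ge x$.

\begin{Lemma}\label{sz}
There are constants $c,C>0$ such that, for large $n$ and all $u\in\gamma$,
$$
|\Theta_{t,x}(u)|\le C\,\Theta_{t,x}(u_*)\,e^{-c\,s(u)/\ell}\,,
$$
where $s(u)$ is the distance from $u_*$ to $u$ along $\gamma$.
\end{Lemma}

\begin{proof}
By symmetry, consider the upper half of $\gamma$. Starting from $u_*$, it is
parametrized by $W-1-\log W=-i\phi$, $0\le\phi\le\pi$. Thus
$dW/W=-i\,d\phi/(W-1)$. Put $\Delta=u-u_*$ and $H(u)=(u-x)f'(u)$. Then
\begin{equation}\label{dphi}
\frac{d\,\Re f}{d\phi}=a\,\Im\frac{H(u)}\Delta\,,\qquad
\left|\frac{du}{d\phi}\right|\le\frac{a^2}{|\Delta|}\,.
\end{equation}
Since $e_j(j-x)=-|j-x|$, particles and holes enter $H$ with the same sign:
$$
H(u)=(u-x)\log(1-t)+\text{const}-\sum_j\frac{|j-x|}{u-j}\,.
$$
It follows that
\begin{equation}\label{ImH}
\Im\frac{H(u)}\Delta=-\Im u\left[\frac{H(u_*)}{|\Delta|^2}+
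\sum_j\frac{|j-x|}{(u_*-j)\,|u-j|^2}\right].
\end{equation}
By Lemma \ref{local}, $|H(u_*)|\le C_1\si$ for a constant $C_1$, and
$$
\sum_j\frac{|j-x|}{(u_*-j)^3}=-\frac{H''(u_*)}2
=-\frac{af'''(u_*)}2-f''(u_*)\sim\frac\si{\ell^2}\,.
$$
Moreover, $|u-j|\le(u_*-j)(1+2|\Delta|/d)$. So the bracket in \eqref{ImH} is at
least
$$
\frac\si{|\Delta|^2}\left[\frac12\left(\frac\ell{|\Delta|}+2\ep\right)^{-2}
-C_1\right].
$$
For a large constant $B$ and large $n$, this is at least $\si/|\Delta|^2$
whenever $|\Delta|\ge B\ell$. As $a\sim\si\ell$, \eqref{dphi} gives
$$
\frac{d\,\Re f}{ds}\le-\frac1{2\ell}\,\frac{\Im u}{|\Delta|}\,,\qquad
|\Delta|\ge B\ell\,.
$$
The ratio $\Im u/|\Delta|=\Im W/|W-1|$ is nonnegative on the whole upper arc.
On the first half of its length, it is bounded below by a positive absolute
constant. The part $|\Delta|\le B\ell$ is an initial arc of length $O(\ell)$,
on which \eqref{cubic} applies. The Lemma follows.
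\end{proof}

\subsection{Conclusion of the proof of Proposition \ref{fdd}}

\subsubsection{}
Let $(t,x)$ and $(t',x')$ correspond to $(\tau,\xi)$ and $(\tau',\xi')$, with
$\tau,\tau'$ fixed. We multiply $\cK$ by
$\Theta_{t',x'}(u_*)/\Theta_{t,x}(u_*)$, which does not change the correlation
functions, and by the scale factor $\si$.

In \eqref{K}, take $u\in\gamma$ and $\Re v=v_0$, with $A\ge|\tau'|+2$. Put
$u=u_*+\ell z$ and $v=u_*+\ell z'$. Then $|z'-z|\ge A$, and $\rho/(v-x')$ is
bounded and tends to $1$ for fixed $z'$. Lemmas \ref{vert} and \ref{sz} justify
dominated convergence. By \eqref{cubic}, the double integral tends to
\begin{equation}\label{lim1}
\frac1{(2\pi i)^2}\iint
\frac{e^{\xi z-\tau z^2-z^3/3}}{e^{\xi'z'-\tau'z'^2-z'^3/3}}\,
\frac{dz\,dz'}{z'-z}\,.
\end{equation}
Here $z$ runs upward along the rays $\arg z=\pm3\pi/4$, and $z'$ runs upward
along $\Re z'=A$.

\subsubsection{}
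For $\tau<\tau'$, the first term of \eqref{K} becomes, by \eqref{shift},
$$
-\si\binom am p^m(1-p)^{a-m}\,,\qquad a=u_*-x\,,\quad m=x'-x\,,\quad
p=\frac{t'-t}{1-t}\,.
$$
We have $p\to0$, $ap=2\si^2(\tau'-\tau)+o(\si)$, and
$m-ap=\si(\xi'-\xi)+o(\si)$. By Stirling's formula, the limit is
\begin{equation}\label{lim2}
-\frac1{\sqrt{4\pi(\tau'-\tau)}}\,
\exp\left(-\frac{(\xi'-\xi)^2}{4(\tau'-\tau)}\right).
\end{equation}

\subsubsection{}
In \eqref{lim1}, write $1/(z'-z)=\int_0^\infty e^{-\zeta(z'-z)}d\zeta$. We use
the standard integrals, see \cite{J2},
\begin{gather*}
\frac1{2\pi i}\int e^{z^3/3+\tau z^2-\xi z}\,dz
=e^{2\tau^3/3+\tau\xi}\Ai(\xi+\tau^2)\,,\\
\int_{-\infty}^\infty e^{\zeta s}\Ai(y+\zeta)\Ai(y'+\zeta)\,d\zeta=
\frac{e^{s^3/12-s(y+y')/2-(y-y')^2/(4s)}}{\sqrt{4\pi s}}\,,\quad s>0\,.
\end{gather*}
They show that the limit of the rescaled kernel, given by \eqref{lim1} and
\eqref{lim2}, is
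$$
\frac{e^{2\tau'^3/3+\tau'\xi'}}{e^{2\tau^3/3+\tau\xi}}\;
\mathsf A(\tau,\xi+\tau^2;\tau',\xi'+\tau'^2)\,.
$$
By \eqref{ext}, this is a correlation kernel for the points
$\cA_i(\tau)-\tau^2$. The convergence is uniform for bounded $\xi,\xi'$. Hence,
at any finite set of times, the numbers of rescaled points in bounded intervals
converge jointly in law.

\subsubsection{}
The same contours apply to \eqref{count}. The expected number of rescaled
points above $\xi$ tends to
$$
\int_0^\infty\zeta\,\Ai(\xi+\tau^2+\zeta)^2\,d\zeta\,,
$$
which vanishes as $\xi\to+\infty$. So the numbers of points in half-lines
$(\xi,\infty)$ also converge jointly in law, and with them the largest points
at each time. The $i$th largest point is $X_i(\tau)-i/\si$, and $\si\to\infty$.
Proposition \ref{fdd} is proved. \qed

\end{document}
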